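\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\ph}{\varphi}
\newcommand{\pr}{\operatorname{pr}}

\title{Godbillon-Vey invariants for H\"older foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The classifying space for transversely oriented codimension one foliations
of class $C^{1}$ is contractible, while the Godbillon-Vey invariant exists
in class $C^{1+\al}$ for $\al>1/2$. We show that contractibility fails for
arbitrarily small positive $\al$. For $q\geq 3$ and $1/(q+1)<\al<1/q$ there
are infinitely many characteristic classes of degree $q+2$ which vary
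continuously and independently.
\end{abstract}

\maketitle

In this paper we construct characteristic classes for codimension one
foliations that are too rough to have a Godbillon-Vey invariant. The
foliations are of class $C^{1+\al}$, meaning that their holonomy maps have
$\al$-H\"older derivatives. The degree of the classes is about $1/\al$, and
they vanish on all $C^{2}$ foliations.

Recall that transversely oriented codimension one Haefliger structures of
class $C^{r}$ have a classifying space $B\Gamma^{r}$, see~\cite{Ha}. For
$r\geq 2$ it carries the Godbillon-Vey class~\cite{GV}, which takes all
real values on integral cycles by a theorem of Thurston~\cite{Th1};
see~\cite{KMM} for recent work on the real analytic case. At the other
extreme, Tsuboi~\cite{T1} proved that $B\Gamma^{1}$ is contractible. Hurder
and Katok~\cite{HK} extended the Godbillon-Vey class to $C^{1+\al}$ for
$\al>1/2$, and Tsuboi's study of its domain of definition~\cite{T2,T3}
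identifies $1/2$ as the threshold for this class. This work leads to the
question whether the $C^{1}$ theorem persists below the threshold: is
$B\Gamma^{1+\al}$ contractible for $\al<1/2$, or at least for small $\al$?
To our knowledge, no non-zero cohomology class was known in this range.

We answer the question negatively. If $q\geq 3$ and
$\frac{1}{q+1}<\al<\frac1q$, then for every $N$ our classes define a
surjection
$$
H_{q+2}(B\Gamma^{1+\al},\Z)\longrightarrow\R^{N} \ ,
$$
see Theorem~\ref{t:main}. This covers every $\al<1/3$ for which $1/\al$ is
not an integer. We do not decide what happens for the other exponents
$\al\leq 1/2$.

The construction has a parallel in work of Kotschick~\cite{K}. He treats the
parameter $t$ of a family of foliations as an additional transverse
direction, and so obtains invariants
$\dot\beta\wedge\beta\wedge(d\beta)^{q}$ which can be integrated over $t$.
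Here $\beta$ represents the Reeb class, and the calculations work because
$(q+1)$-fold products in the ideal of a codimension $q$ foliation vanish. A
single H\"older foliation comes with a parameter of its own, the scale $t$
at which one looks at it. We replace $d\beta$ by increments of the Reeb
cocycle at scale $t$. A product of $q$ increments is in general not
integrable over the scales, but a product of $q+1$ increments is. In this
sense the foliation behaves as if it had codimension $q$.

Several ingredients have precedents. The coboundary of an invariant
density on configurations is modelled on the Liouville cocycle, as used by
Navas~\cite{N}. That lower H\"older regularity calls for cocycles of higher
degree is familiar from Connes's cyclic cohomology~\cite{C}. Our cycles use
infinite repetition, which goes back to Mather~\cite{M}, with pieces that
multiply as they shrink, as in~\cite{T1,T3}.

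Section~\ref{s:GV} recalls the \v{C}ech description of the Godbillon-Vey
class. In Section~\ref{s:def} we define the new classes, and in
Section~\ref{s:vanish} we prove two vanishing results.
Section~\ref{s:cycles} constructs the cycles, and Section~\ref{s:var}
contains the main theorem. In Section~\ref{s:last} we comment on the
excluded exponents.

All Haefliger structures are transversely oriented and of codimension one.
Diffeomorphism groups are considered as discrete groups.

\section{The Godbillon-Vey cocycle}\label{s:GV}

Let $\FF$ be a $C^{1+\al}$ Haefliger structure on a compact polyhedron $M$.
Its graph provides every $p\in M$ with a transversal $L_{p}$, an oriented
interval containing $p$. An atlas consists of a finite open cover
$\{V_{i}\}$ and of coordinates $h_{i}$ on $L_{p}$ for $p\in V_{i}$. The
changes of coordinates are increasing $C^{1+\al}$ diffeomorphisms, locally
independent of $p$. These data are given as germs. By compactness, after
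shrinking the cover we can choose representatives with the same properties
on intervals of a fixed size around $p$, and with uniformly bounded
$C^{1+\al}$ norms. Two such choices agree on intervals of a smaller fixed
size.

We write cochains as functions of tuples of coordinates, and $\delta$ for
the usual alternating sum. The {\it Reeb cocycle} is the $\al$-H\"older
function
$$
u(h_{0},h_{1})=\log (dh_{1}/dh_{0}) \ .
$$
It satisfies $\delta u=0$, and is the \v{C}ech counterpart of the form
$\beta$.

Pulling back the sheaves of locally Lipschitz functions and of locally
bounded measurable densities on $\R$ by the coordinates, we obtain sheaves
$\mathcal{A}$ and $\LL$ on $M$. Differentiation gives an exact sequence
\begin{equation}\label{eq:seq}
0\longrightarrow\R\longrightarrow\mathcal{A}\longrightarrow\LL
\longrightarrow 0 \ ,
\end{equation}
with connecting homomorphism
$\Delta\colon H^{k}(M,\LL)\to H^{k+1}(M,\R)$. If $\FF$ is of class $C^{2}$,
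then its Godbillon-Vey class is, up to sign, the image under $\Delta$ of
the cocycle $u(h_{0},h_{1})\,du(h_{1},h_{2})$.

\begin{prop}\label{p:fibre}
Let $\pi\colon E\to B$ be a flat oriented circle bundle over a closed
oriented $k$-manifold. Let $\zeta$ be a \v{C}ech $k$-cocycle on $B$ with
values in $\pi_{*}\LL$, and let $\int\zeta$ be the real cocycle obtained by
integrating the densities over the fibres. Then
$\langle\Delta[\pi^{*}\zeta],[E]\rangle=\pm\langle[\int\zeta],[B]\rangle$,
with a sign depending only on $k$.
\end{prop}
\begin{proof}
The connecting homomorphism $\pi_{*}\LL\to R^{1}\pi_{*}\R=\R$
of~\eqref{eq:seq} is the integration of densities. The Leray spectral
sequence is compatible with connecting homomorphisms, and its edge map
$H^{k+1}(E,\R)\to H^{k}(B,R^{1}\pi_{*}\R)$ is integration along the fibre.
\end{proof}

Let $G$ be the group of $C^{1+\al}$ diffeomorphisms of $\R$ with compact
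support in $(0,1)$. It also acts on $\R/\Z$. Its homology is computed by
the complex $C_{*}(G)$ generated by tuples $(g_{0},\ldots,g_{k})$ modulo
simultaneous right multiplication. We put
$$
[f_{1}|\ldots|f_{k}]=(1,f_{1},f_{2}f_{1},\ldots,f_{k}\cdots f_{1}) \ .
$$
For an open set $U$, let $G_{U}$ consist of the elements of $G$ which are
the identity outside $U$. If $U$ and $V$ are disjoint, then $G_{U}$ and
$G_{V}$ commute, and the shuffle product is a chain map
$$
\times\colon C_{*}(G_{U})\otimes C_{*}(G_{V})\longrightarrow C_{*}(G) \ .
$$
It is associative and graded commutative.

\section{A $(q+2)$-dimensional Godbillon-Vey invariant}\label{s:def}

Fix an integer $q\geq 1$ and an exponent $\frac{1}{q+1}<\al\leq 1$. For an
oriented interval $L$, let $X(L)$ be the space of configurations
$x_{0}<\ldots<x_{q}$ in $L$. On $X=X(\R)$ we define the {\it scale} $t$ and
the {\it shape} $s=(s_{1},\ldots,s_{q-1})$ by
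$$
t=x_{q}-x_{0} \ , \qquad s_{i}=(x_{i}-x_{0})/t \ .
$$
The shapes form an open simplex $\Sigma$. The density
\begin{equation}\label{eq:nu}
\nu=t^{-q-1}dx_{0}\cdots dx_{q}=t^{-2}dx_{0}\,dt\,ds
\end{equation}
is invariant under increasing affine maps.

Our classes depend on a function $\ph\in C^{\infty}_{c}(\Sigma)$. Choose
also a smooth function $\chi\colon[0,\infty)\to[0,1]$ which equals $1$ near
$0$ and vanishes on $[1,\infty)$, and put
$$
\mu=\ph(s)\,\nu \ , \qquad \mu_{\ep}=\chi(t/\ep)\,\mu \ .
$$
Like $\nu$, the density $\mu$ is affinely invariant. It is almost invariant
under $C^{1+\al}$ maps, in the following sense.

\begin{prop}\label{p:est}
Let $g$ be an increasing $C^{1+\al}$ diffeomorphism between compact
intervals. There is a constant $C$, independent of $\ep\leq 1$, such that
$g^{*}\mu_{\ep}-\mu_{\ep}$ vanishes for $t\geq C\ep$, and
\begin{alignat}{2}
|g^{*}\mu_{\ep}-\mu_{\ep}| &\leq C\,(t^{\al}+|\log g'(x_{0})|)\,\nu
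&\quad&\text{everywhere,}\label{eq:est1}\\
|g^{*}\mu_{\ep}-\mu_{\ep}| &\leq C\,t^{\al}\,\nu
&&\text{for } t\leq\ep/C \ .\label{eq:est2}
\end{alignat}
\end{prop}
\begin{proof}
On $[x_{0},x_{q}]$ we have $g'=g'(x_{0})(1+O(t^{\al}))$. Thus the image of
the configuration has scale $t'=g'(x_{0})\,t\,(1+O(t^{\al}))$ and shape
$s'=s+O(t^{\al})$. It follows that
$$
g^{*}\mu=\ph(s')\prod_{i=0}^{q}\frac{g'(x_{i})\,t}{t'}\ \nu
=\mu+O(t^{\al})\,\nu \ .
$$
Now write
$$
g^{*}\mu_{\ep}-\mu_{\ep}=\chi(t'/\ep)(g^{*}\mu-\mu)
+(\chi(t'/\ep)-\chi(t/\ep))\,\mu \ .
$$
The last coefficient vanishes unless $t$ is comparable to $\ep$. It is
$O(|\log(t'/t)|)$ because $\chi\circ\exp$ is Lipschitz.
\end{proof}

For coordinates $h_{0},\ldots,h_{q}$ on $L$, define a function on $X(L)$ by
$$
\theta(h_{0},\ldots,h_{q})=\prod_{i=1}^{q}
\bigl(u(h_{i-1},h_{i})(x_{i})-u(h_{i-1},h_{i})(x_{i-1})\bigr) \ .
$$
This is our substitute for $(d\beta)^{q}$. It is a cup product of $q$
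cocycles, so $\delta\theta=0$, and it is $O(t^{q\al})$. Consider the
density-valued cochain
$$
\sigma_{\ep}(h_{0},\ldots,h_{q})=\theta(h_{0},\ldots,h_{q})\,
h_{0}^{*}\mu_{\ep} \ .
$$
As $\theta$ is a cocycle, $\omega_{\ep}=\delta\sigma_{\ep}$ is given by
\begin{equation}\label{eq:omega}
\omega_{\ep}(h_{0},\ldots,h_{q+1})=\theta(h_{1},\ldots,h_{q+1})\,
(h_{1}^{*}\mu_{\ep}-h_{0}^{*}\mu_{\ep}) \ .
\end{equation}

By~\eqref{eq:est2} we have $\omega_{\ep}=O(t^{(q+1)\al})\,\nu$ for small
$t$. Since $(q+1)\al>1$, formula~\eqref{eq:nu} shows that we can integrate
out $x_{1},\ldots,x_{q}$. The result is a bounded density in $x_{0}$, which
we denote by $\pr_{*}\omega_{\ep}$. The same integral need not converge for
$\sigma_{\ep}$.

\begin{thm}\label{t:def}
Let $\FF$ be a $C^{1+\al}$ Haefliger structure on a compact polyhedron $M$.
For small $\ep$, the cochain $\pr_{*}\omega_{\ep}$ is a \v{C}ech cocycle
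with values in $\LL$. The class
$$
GV_{\ph}(\FF)=\Delta[\pr_{*}\omega_{\ep}]\in H^{q+2}(M,\R)
$$
does not depend on $\ep$, on $\chi$, or on the atlas, and it is natural
under pullbacks.
\end{thm}
\begin{proof}
The density $\omega_{\ep}$ is supported where $t\leq C\ep$. For small $\ep$
the germ of $\pr_{*}\omega_{\ep}$ at $p$ therefore involves only the part of
$L_{p}$ on which our representatives are defined, and it is locally
independent of $p$. It is a cocycle because $\delta\omega_{\ep}=0$ and each
term of this identity is integrable.

Let $\sigma'$ and $\omega'$ come from other choices of $\ep$ and $\chi$.
Then $\sigma_{\ep}-\sigma'$ vanishes for small $t$, so it is integrable,
and
$$
\pr_{*}\omega_{\ep}-\pr_{*}\omega'=\delta\pr_{*}(\sigma_{\ep}-\sigma') \ .
$$
Given two atlases, we can now take $\ep$ small enough for their union. The
cocycle of the union restricts to the two given cocycles, so these have the
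same class in $H^{q+1}(M,\LL)$. Naturality follows by pulling back an
atlas.
\end{proof}

Cycles and homologies are carried by compact polyhedra. Thus $GV_{\ph}$
defines a class in $H^{q+2}(B\Gamma^{1+\al},\R)$, and its value on a closed
oriented foliated $(q+2)$-manifold is a cobordism invariant.

\begin{rem}
For $q=1$ the simplex $\Sigma$ is a point; take $\ph=1$. We have
$\int_{0}^{\infty}(\chi(e^{u}t/\ep)-\chi(t/\ep))\,dt/t=-u$. Hence, for
$C^{2}$ foliations, $\pr_{*}\omega_{\ep}$ converges to
$-u(h_{0},h_{1})\,du(h_{1},h_{2})$ as $\ep\to 0$, and the construction
returns the usual Godbillon-Vey cocycle.
\end{rem}

Regarding elements of $G$ as coordinates on $\R$, we put
$$
c_{\ep}(g_{0},\ldots,g_{q+1})=\int_{X}\omega_{\ep}(g_{0},\ldots,g_{q+1}) \ .
$$
The integral converges because $\theta$ vanishes on configurations which
miss $[0,1]$. A change of variables shows that it is invariant under right
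multiplication. As in the proof of Theorem~\ref{t:def}, $c_{\ep}$ is a
cocycle whose class $c_{\ph}\in H^{q+1}(G,\R)$ is independent of $\ep$.

Suppose that $B$ is a closed oriented $(q+1)$-manifold and that $E\to B$ is
the flat circle bundle associated with a map $f\colon B\to BG$.
Translations preserve $\mu_{\ep}$ and have $u=0$, so the local
trivialisations of $E$ turn $\pr_{*}\omega_{\ep}$ into a cocycle on $B$
with values in $\pi_{*}\LL$. Proposition~\ref{p:fibre} gives
\begin{equation}\label{eq:bundle}
\langle GV_{\ph},[E]\rangle=\pm\, c_{\ph}(f_{*}[B]) \ .
\end{equation}

\section{Vanishing theorems}\label{s:vanish}

The classes just defined are invisible on smoother foliations.

\begin{thm}\label{t:smooth}
If $\FF$ is of class $C^{1+\al'}$ with $\frac1q<\al'\leq 1$, then
$GV_{\ph}(\FF)=0$.
\end{thm}
\begin{proof}
Now $\sigma_{\ep}=O(t^{q\al'})\,\nu$ is integrable, and so
$\pr_{*}\omega_{\ep}=\delta\pr_{*}\sigma_{\ep}$.
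\end{proof}

The next result will let us ignore most of the simplices in our cycles.
Call a $(q+1)$-chain of $G$ {\it split} if it is an integral linear
combination of products $y\times y'$ of chains of positive degrees in
$G_{U}$ and $G_{V}$. Here $U$ and $V$ are disjoint open sets, which may
vary from term to term.

\begin{prop}\label{p:split}
If $b$ is split, then $c_{\ep}(b)\to 0$ as $\ep\to 0$.
\end{prop}
\begin{proof}
Consider a simplex $[f_{1}|\ldots|f_{q+1}]=(g_{0},\ldots,g_{q+1})$ of
$y\times y'$. Each $f_{i}$ lies in $G_{U}$ or in $G_{V}$, and both groups
occur. By symmetry we may assume that $f_{1}\in G_{U}$, and that
$f_{j}\in G_{V}$ for some $j\geq 2$.

The function $\log f_{1}'$ vanishes on $\overline V$. On the other hand,
$u(g_{j-1},g_{j})=\log f_{j}'\circ g_{j-1}$ vanishes outside $\overline V$,
because $g_{j-1}$ preserves $V$. A configuration at which
$\theta(g_{1},\ldots,g_{q+1})\neq 0$ must therefore meet $\overline V$, and
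then $\log f_{1}'(x_{0})=O(t^{\al})$. By~\eqref{eq:est1}
and~\eqref{eq:omega} we have $|\omega_{\ep}|\leq Ct^{(q+1)\al}\nu$ with $C$
independent of $\ep$. Integration over $t\leq C\ep$ shows that $c_{\ep}$ is
$O(\ep^{(q+1)\al-1})$ on this simplex.
\end{proof}

\section{Self-similar cycles}\label{s:cycles}

From now on $q\geq 3$ and $\frac{1}{q+1}<\al<\frac1q$. Put
$$
m=2^{q} \ , \qquad \lambda=2^{-1/\al} \ .
$$
The upper bound on $\al$ says that $m\lambda<1$. So we can fix pairwise
disjoint compact intervals $I_{0},I_{1},\ldots,I_{m}$ in $(0,1)$, with
$I_{1},\ldots,I_{m}$ of length $\lambda$. For $j\geq 1$ let $T_{j}$ be the
increasing affine map taking $[0,1]$ onto $I_{j}$. For a word
$w=j_{1}\ldots j_{n}$ in the letters $1,\ldots,m$, possibly empty, put
$|w|=n$ and $T_{w}=T_{j_{1}}\cdots T_{j_{n}}$. The intervals $T_{w}(I_{0})$
are pairwise disjoint.

Let $J_{1}<\ldots<J_{q}$ be disjoint open intervals in $I_{0}$, and let
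$\xi_{i}$ be a smooth function with compact support in $J_{i}$. Denote by
$e_{i}(a)$ the time $a$ map of the vector field $\xi_{i}\,\partial/\partial x$.
We define
$$
f_{i}(a)=T_{w}\,e_{i}(2^{-|w|}a)\,T_{w}^{-1}\quad\text{on }T_{w}(I_{0}) \ ,
$$
and let $f_{i}(a)$ be the identity outside these intervals. Its
linearisation in $a$ is described by the function
$$
\psi_{i}=\sum_{w}2^{-|w|}\,\xi_{i}'\circ T_{w}^{-1} \ .
$$

\begin{prop}\label{p:reg}
The maps $f_{i}(a)$ belong to $G$. The function $\psi_{i}$ is
$\al$-H\"older, and $\log f_{i}(a)'-a\psi_{i}$ is $2\al$-H\"older.
\end{prop}
\begin{proof}
Let $0<\gamma\leq 1$. Suppose that a function vanishes outside the
interiors of the $T_{w}(I_{0})$, and has Lipschitz constant
$O(\lambda^{|w|(\gamma-1)})$ on $T_{w}(I_{0})$. Then it is
$\gamma$-H\"older. For two points of the same interval this is immediate,
and otherwise one compares each point with an endpoint of its interval.

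Let $v$ equal $\log f_{i}(a)'$ on each $T_{w}(I_{0})$, and $0$ elsewhere.
We have $\log e_{i}(\tau)'=\tau\xi_{i}'+O(\tau^{2})$ in the $C^{1}$ norm,
and $2^{-|w|}=\lambda^{|w|\al}$. So the criterion applies to $v$ and
$\psi_{i}$ with $\gamma=\al$, and to $v-a\psi_{i}$ with $\gamma=2\al$.
Finally, $e^{v}-1$ has integral zero over each $T_{w}(I_{0})$. Hence
$f_{i}(a)(x)=x+\int_{0}^{x}(e^{v}-1)$, which is of class $C^{1+\al}$.
\end{proof}

The $f_{i}(a)$ form a one-parameter subgroup of $G_{\Omega_{i}}$, where
$\Omega_{i}=\bigcup_{w}T_{w}(J_{i})$. The open sets $\Omega_{i}$ are
pairwise disjoint. For every non-empty subset $S\subset\{1,\ldots,q\}$ we
therefore have a cycle
$$
y_{S}(a)=\prod_{i\in S}\,[f_{i}(a)]\in C_{|S|}(G) \ ,
$$
where the product is the shuffle product, taken in increasing order.

We can halve the parameter in two ways. Put $f_{i}^{0}=e_{i}(2a)$ and
$f_{i}^{j}=T_{j}f_{i}(a)T_{j}^{-1}$ for $j\geq 1$. Then
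$$
f_{i}(2a)=f_{i}(a)^{2}=f_{i}^{0}f_{i}^{1}\cdots f_{i}^{m} \ .
$$
Thus $2[f_{i}(a)]$ is homologous to $\sum_{j}[f_{i}^{j}]$ in
$G_{\Omega_{i}}$. Applying this to one factor at a time, we see that
\begin{equation}\label{eq:two}
2^{|S|}y_{S}(a)-\sum_{r\colon S\to\{0,\ldots,m\}}y^{r} \ ,
\qquad\text{where}\quad y^{r}=\prod_{i\in S}\,[f_{i}^{r(i)}] \ ,
\end{equation}
is a boundary. For $|S|=q$ it is the boundary of a split chain.

Fix a compact interval $I\subset(0,1)$ whose interior contains all the
$I_{j}$. For $j\geq 1$ choose a smooth $\widetilde T_{j}\in G$ which agrees
with $T_{j}$ on $I$. If $r$ is the constant map with value $j\geq 1$, then
$y^{r}$ is the conjugate of $y_{S}(a)$ by $\widetilde T_{j}$. We call these
$m$ maps $r$ {\it principal}.

\begin{prop}\label{p:lower}
If $|S|<q$, then $y_{S}(a)$ is a boundary. If $|S|=q$ and $r$ is not
principal, then $y^{r}$ is the boundary of a split chain.
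\end{prop}
\begin{proof}
We use induction on $|S|$, and begin with a non-principal $r$. Suppose that
$r(i)=0$ for some $i$. The group of compactly supported smooth
diffeomorphisms of $J_{i}$ is perfect, see~\cite{Th2}. Hence $[f_{i}^{0}]$
bounds in $G_{J_{i}}$, and we multiply a bounding chain by the other
factors of $y^{r}$.

Otherwise $r$ is not constant, and $S'=r^{-1}(j)$ is a proper non-empty
subset of $S$ for some $j\geq 1$. The factors indexed by $S'$ form the
cycle $T_{j}y_{S'}(a)T_{j}^{-1}$. By induction this bounds in
$T_{j}GT_{j}^{-1}$, whose elements are supported in the interior of
$I_{j}$. The other factors are supported in the interiors of the other
intervals, and again we multiply. In both cases $y^{r}$ bounds, and the
bounding chain is split if $|S|=q$.

Now let $|S|<q$. Conjugation acts trivially on homology,
so~\eqref{eq:two} shows that $n=2^{q}-2^{|S|}\neq 0$ annihilates the class
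of $y_{S}(a)$, for every $a$. As the $f_{i}$ are one-parameter groups,
$y_{S}(a)$ is homologous to $n^{|S|}y_{S}(a/n)$. Therefore it is a
boundary.
\end{proof}

Take $S=\{1,\ldots,q\}$ and write $y=y_{S}(a)$. Let $P_{j}$ be the prism
operator
$$
P_{j}(g_{0},\ldots,g_{q})=\sum_{i=0}^{q}(-1)^{i}
(g_{0},\ldots,g_{i},\widetilde T_{j}g_{i},\ldots,\widetilde T_{j}g_{q}) \ .
$$
Then $\partial P_{j}y=\widetilde T_{j}y\widetilde T_{j}^{-1}-y$. In this
degree the coefficient $2^{q}$ in~\eqref{eq:two} equals the number of
principal terms. By Proposition~\ref{p:lower} there is thus a split chain
$b$ such that
$$
z(a)=\sum_{j=1}^{m}P_{j}y-b
$$
is an integral $(q+1)$-cycle of $G$. It does not depend on $\ph$.

To evaluate $c_{\ph}$ on it, define for functions $v_{1},\ldots,v_{q}$ on
$\R$
$$
\Theta(v_{1},\ldots,v_{q})=
\det\bigl(v_{k}(x_{i})-v_{k}(x_{i-1})\bigr)_{1\leq i,k\leq q} \ .
$$
Put $\psi_{i}^{0}=\xi_{i}'$ and
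$\psi_{i}^{j}=\frac12\psi_{i}\circ T_{j}^{-1}$ for $j\geq 1$. Then
$\psi_{i}^{j}$ is supported in $I_{j}$, and $\psi_{i}=\sum_{j}\psi_{i}^{j}$.
We abbreviate
$\Theta^{r}=\Theta(\psi_{1}^{r(1)},\ldots,\psi_{q}^{r(q)})$.

If $r$ is not principal, then a configuration with $\Theta^{r}\neq 0$ meets
two disjoint compact subsets of $[0,1]$. These are two of the $I_{j}$ if
$r$ is not constant, and the supports of $\xi_{1}$ and $\xi_{2}$ if $r=0$.
As the shape is confined to the support of $\ph$, the density
$\Theta^{r}\mu$ has compact support in $X$. So we can define
\begin{equation}\label{eq:kappa}
\kappa_{\ph}(\xi)=\sum_{r\text{ not principal}}\ \int_{X}\Theta^{r}\mu \ .
\end{equation}

\begin{thm}\label{t:eval}
For every $a\in\R$ we have $c_{\ph}(z(a))=(2a)^{q}\,\kappa_{\ph}(\xi)$.
\end{thm}
\begin{proof}
The number $c_{\ph}(z(a))=c_{\ep}(z(a))$ is independent of $\ep$. By
Proposition~\ref{p:split} it is the limit of $\sum_{j}c_{\ep}(P_{j}y)$ as
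$\ep\to 0$.

The cycle $y$ is the signed sum of the simplices
$(g_{0},\ldots,g_{q})=[f_{\pi(1)}(a)|\ldots|f_{\pi(q)}(a)]$ over all
permutations $\pi$. Since the $\Omega_{i}$ are disjoint and
$\widetilde T_{j}$ is affine on $I$, we have
$$
u(\widetilde T_{j}g_{k-1},\widetilde T_{j}g_{k})=u(g_{k-1},g_{k})
=\log f_{\pi(k)}(a)' \ .
$$
On every simplex of $P_{j}y$ the product $\theta$ in~\eqref{eq:omega}
contains an increment of one of these functions. For small $\ep$, the
density $\omega_{\ep}$ is therefore supported on configurations contained
in $I$.

For the terms of $P_{j}$ with $i\geq 1$, the product $\theta$ also contains
an increment of $u(g_{i},\widetilde T_{j}g_{i})$. This function is constant
on $I$, so these terms contribute nothing. For the term with $i=0$ we use
$g_{0}=1$ and $T_{j}^{*}\mu_{\ep}=\mu_{\ep/\lambda}$. Summing over $\pi$,
we find
$$
c_{\ep}(P_{j}y)=\int_{X}\Theta(\log f_{1}(a)',\ldots,\log f_{q}(a)')\,
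(\mu_{\ep/\lambda}-\mu_{\ep}) \ .
$$
By Proposition~\ref{p:reg} the determinant is
$a^{q}\Theta(\psi_{1},\ldots,\psi_{q})+O(t^{(q+1)\al})$. The integral of
the error tends to zero with $\ep$. Hence
\begin{equation}\label{eq:lim}
c_{\ph}(z(a))=2^{q}a^{q}\lim_{\ep\to 0}
\bigl(R(\ep)-R(\ep/\lambda)\bigr) \ ,
\end{equation}
where
$$
R(\ep)=\int_{X}\Theta(\psi_{1},\ldots,\psi_{q})\,(\mu-\mu_{\ep}) \ .
$$
This integral converges. Indeed, the $\psi_{i}$ are non-zero on disjoint
sets, so at least two points of a contributing configuration lie in
$[0,1]$, and this bounds its scale from above.

Now expand $\Theta(\psi_{1},\ldots,\psi_{q})=\sum_{r}\Theta^{r}$. For a
principal $r$ with value $j$, the change of variables $T_{j}$ gives
$$
\int_{X}\Theta^{r}\,(\mu-\mu_{\ep})=2^{-q}R(\ep/\lambda) \ .
$$
There are $2^{q}$ such terms. The others have compact support in $X$, so
for small $\ep$ they add up to $\kappa_{\ph}(\xi)$. Thus
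$R(\ep)=R(\ep/\lambda)+\kappa_{\ph}(\xi)$ for small $\ep$, and the claim
follows from~\eqref{eq:lim}.
\end{proof}

\section{Continuous variation}\label{s:var}

It remains to show that the numbers $\kappa_{\ph}(\xi)$ are non-zero and
independent. Write $\mu=F\,dx_{0}\cdots dx_{q}$. On the space of $q$-point
configurations $p_{1}<\ldots<p_{q}$ define a smooth function
\begin{equation}\label{eq:k}
k_{\ph}(p)=\sum_{i=0}^{q}(-1)^{i}\int_{p_{i}}^{p_{i+1}}
F(p_{1},\ldots,p_{i},x,p_{i+1},\ldots,p_{q})\,dx \ ,
\end{equation}
with $p_{0}=-\infty$ and $p_{q+1}=\infty$. Let
$D=\partial^{q}/\partial p_{1}\cdots\partial p_{q}$.

\begin{prop}\label{p:approx}
For all $\ph_{1},\ldots,\ph_{N}$ and every $p$, the vector
$(-1)^{q}(Dk_{\ph_{l}}(p))_{l}\in\R^{N}$ lies in the closure of the set of
vectors $(\kappa_{\ph_{l}}(\xi))_{l}$.
\end{prop}
\begin{proof}
Let $\xi_{1},\ldots,\xi_{q}$ be any smooth functions with compact supports
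in disjoint intervals $J_{1}<\ldots<J_{q}$ of $\R$, and put
$$
K_{\ph}(\xi)=\int_{X}\Theta(\xi_{1}',\ldots,\xi_{q}')\,\mu \ .
$$
Choose $x_{*}$ in the interior of $I_{0}$, and let
$\xi_{i}^{\rho}(x)=\rho\,\xi_{i}((x-x_{*})/\rho)$. For small $\rho>0$ these
functions are supported in $I_{0}$, so we can use them in
Section~\ref{s:cycles}. By affine invariance, the term $r=0$ of
$\kappa_{\ph}(\xi^{\rho})$ equals $K_{\ph}(\xi)$.

The other terms of~\eqref{eq:kappa} have non-constant $r$. Their integrands
are supported in a compact subset of $X$ which depends only on $\ph$ and on
the $I_{j}$. The functions $\psi_{i}$ are bounded independently of $\rho$.
They vanish outside a set of measure $O(\rho)$, because
$\sum_{w}\lambda^{|w|}=(1-m\lambda)^{-1}$ is finite. Hence these terms are
$O(\rho)$, and $\kappa_{\ph}(\xi^{\rho})\to K_{\ph}(\xi)$ as $\rho\to 0$.

Now let $J_{i}$ be a short interval around $p_{i}$. A configuration in the
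support of $\mu$ which meets all the $J_{i}$ has its gaps bounded from
below. If the intervals are short enough, it has exactly one point in each
of them, and one further point. The function $\Theta(v_{1},\ldots,v_{q})$
is the determinant of the matrix with rows
$(1,v_{1}(x_{i}),\ldots,v_{q}(x_{i}))$, $0\leq i\leq q$. Expanding along
the row of the further point, and integrating by parts, we obtain
$$
K_{\ph}(\xi)=\int k_{\ph}(p')\prod_{i}\xi_{i}'(p_{i}')\,dp'
=(-1)^{q}\int Dk_{\ph}(p')\prod_{i}\xi_{i}(p_{i}')\,dp' \ .
$$
Let $\xi_{i}$ be a non-negative function of integral one, and let $J_{i}$
shrink to $p_{i}$. Then $K_{\ph}(\xi)\to(-1)^{q}Dk_{\ph}(p)$. The same
choices work for $\ph_{1},\ldots,\ph_{N}$ simultaneously.
\end{proof}

\begin{prop}\label{p:indep}
For every $N$ there are $\ph_{1},\ldots,\ph_{N}$ such that the functions
$Dk_{\ph_{l}}$ are linearly independent.
\end{prop}
\begin{proof}
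Choose $N$ points of $X$ all of whose coordinates are algebraically
independent over $\mathbb{Q}$. Omitting one coordinate in all possible ways
gives $N(q+1)$ configurations of $q$ points. Since $q\geq 3$, the shape of
such a configuration depends on each of its points, and so these shapes are
pairwise distinct. Let $\ph_{l}\geq 0$ be non-zero and supported close to
the shape of the $l$-th chosen point. Then the $N(q+1)$ integrals occurring
in~\eqref{eq:k} are non-zero functions with disjoint supports. Thus the
$k_{\ph_{l}}$ are linearly independent.

On the support of a linear combination $k$ of these functions, all ratios
of the gaps $p_{i+1}-p_{i}$ are bounded. There are at least two gaps. So,
when all variables but one are fixed, $k$ has compact support in the
remaining variable. The same is true of its derivatives. Integrating in one
variable after another, we see that $Dk=0$ implies $k=0$.
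\end{proof}

We can now prove the main result.

\begin{thm}\label{t:main}
Let $q\geq 3$ and $\frac{1}{q+1}<\al<\frac1q$. For every $N$ there are
$\ph_{1},\ldots,\ph_{N}$ such that the homomorphisms
\begin{alignat*}{1}
(c_{\ph_{1}},\ldots,c_{\ph_{N}})&\colon H_{q+1}(G,\Z)\longrightarrow\R^{N} \ ,\\
(GV_{\ph_{1}},\ldots,GV_{\ph_{N}})&\colon
H_{q+2}(B\Gamma^{1+\al},\Z)\longrightarrow\R^{N}
\end{alignat*}
are surjective. Every value of the second one is attained by a flat circle
bundle of class $C^{1+\al}$ over a closed oriented $(q+1)$-manifold.
\end{thm}
\begin{proof}
Take the $\ph_{l}$ from Proposition~\ref{p:indep}. The vectors
$(Dk_{\ph_{l}}(p))_{l}$ span $\R^{N}$. By Proposition~\ref{p:approx}, so do
the vectors $(\kappa_{\ph_{l}}(\xi))_{l}$. Theorem~\ref{t:eval} shows that
the image of the first homomorphism contains all positive multiples of each
of the latter vectors. Being a subgroup, it is all of $\R^{N}$.

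By Thom's theorem~\cite{Thom}, there is an integer $n>0$, depending only on
$q$, such that $n$ times any class in $H_{q+1}(BG,\Z)$ is represented by a
map from a closed oriented manifold. As $\R^{N}$ is divisible, the
remaining claims follow from~\eqref{eq:bundle}.
\end{proof}

The group $G$ is isomorphic to the group
$\operatorname{Diff}_{c}^{1+\al}(\R)$ of compactly supported $C^{1+\al}$
diffeomorphisms of the line. Together with Theorem~\ref{t:smooth} we
obtain:

\begin{cor}
Let $0<\al<\frac13$ with $1/\al\notin\Z$, and put $q=\lfloor 1/\al\rfloor$.
Then $B\Gamma^{1+\al}$ is not contractible, and
$\operatorname{Diff}_{c}^{1+\al}(\R)$ is not acyclic. There are uncountably
many pairwise non-cobordant $C^{1+\al}$ foliations of closed oriented
$(q+2)$-manifolds, none of which is cobordant to a foliation of class
$C^{1+\al'}$ with $\al'>1/q$.
\end{cor}

\section{Final comments}\label{s:last}

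The two bounds on $\al$ play different roles. The lower bound makes
$(q+1)$-fold products of increments integrable over the scales, and this
defines the classes. The upper bound leaves room for $2^{q}$ copies of an
interval on which the diffeomorphisms act with half the amplitude, and this
produces the cycles. For $\al=1/q$ the classes still exist, but
$m\lambda=1$ and there is no room for $I_{0}$. We do not know whether they
are non-zero in this case.

The hypothesis $q\geq 3$ is essential for our cycles. For $q=2$
formula~\eqref{eq:k} gives
$$
k_{\ph}(p)=\frac{1}{(p_{2}-p_{1})^{2}}\int_{0}^{1}
\ph(s)\,\bigl((1-s)-1+s\bigr)\,ds=0 \ .
$$
Thus the method says nothing for $1/3\leq\al\leq 1/2$. It remains possible
that $B\Gamma^{1+\al}$ is contractible for such exponents, although it is
non-contractible both for larger and for smaller ones.

\begin{thebibliography}{99}

\bibitem{C}
A.~Connes, {\it Non-commutative differential geometry}, Publ. Math. IH\'ES
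{\bf 62} (1985), 41--144.

\bibitem{GV}
C.~Godbillon and J.~Vey, {\it Un invariant des feuilletages de codimension
$1$}, C. R. Acad. Sci. Paris {\bf 273} (1971), A92--A95.

\bibitem{Ha}
A.~Haefliger, {\it Homotopy and integrability}, in Manifolds, Amsterdam
1970, Lecture Notes in Math. {\bf 197}, Springer 1971, 133--163.

\bibitem{HK}
S.~Hurder and A.~Katok, {\it Differentiability, rigidity and Godbillon-Vey
classes for Anosov flows}, Publ. Math. IH\'ES {\bf 72} (1990), 5--61.

\bibitem{KMM}
T.~Kitano, Y.~Mitsumatsu and S.~Morita, {\it Real analytic lift of
foliations of Thurston and Tsuboi}, arXiv:2606.01017.

\bibitem{K}
D.~Kotschick, {\it Godbillon-Vey invariants for families of foliations},
arXiv:math/0111137.

\bibitem{M}
J.~N.~Mather, {\it The vanishing of the homology of certain groups of
homeomorphisms}, Topology {\bf 10} (1971), 297--298.

\bibitem{N}
A.~Navas, {\it Actions de groupes de Kazhdan sur le cercle}, Ann. Sci.
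\'Ecole Norm. Sup. {\bf 35} (2002), 749--758.

\bibitem{Thom}
R.~Thom, {\it Quelques propri\'et\'es globales des vari\'et\'es
diff\'erentiables}, Comment. Math. Helv. {\bf 28} (1954), 17--86.

\bibitem{Th1}
W.~Thurston, {\it Noncobordant foliations of $S^{3}$}, Bull. Amer. Math.
Soc. {\bf 78} (1972), 511--514.

\bibitem{Th2}
W.~Thurston, {\it Foliations and groups of diffeomorphisms}, Bull. Amer.
Math. Soc. {\bf 80} (1974), 304--307.

\bibitem{T1}
T.~Tsuboi, {\it On the foliated products of class $C^{1}$}, Ann. of Math.
{\bf 130} (1989), 227--271.

\bibitem{T2}
T.~Tsuboi, {\it Area functionals and Godbillon-Vey cocycles}, Ann. Inst.
Fourier {\bf 42} (1992), 421--447.

\bibitem{T3}
T.~Tsuboi, {\it Small commutators in piecewise linear homeomorphisms of the
real line}, Topology {\bf 34} (1995), 815--857.

\end{thebibliography}

\end{document}
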